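\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{corollary}[theorem]{\sc Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\sc Remark}
\newtheorem{example}[theorem]{\sc Example}
\numberwithin{equation}{section}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\fl}[1]{\lfloor{#1}\rfloor}
\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}
\def\mE{\mathbf{E}}\def\mP{\mathbf{P}}
\def\mVar{\mathbf{Var}}\def\mCov{\mathbf{Cov}}
\def\ind{\mathbf{1}}\def\cA{\mathcal{A}}
\def\wh{\widehat}\def\wt{\widetilde}
\def\e{\varepsilon}
\allowdisplaybreaks[2]

\begin{document}
\title[Nonlinear harness processes]{Nonlinear harness processes: KPZ fluctuation exponents without convexity}
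\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Harness, KPZ universality class, Edwards-Wilkinson universality class, zero range process, interacting diffusions, second class particle, superdiffusivity, log-concavity, process tightness}

\begin{abstract}
We study stationary monotone growth processes in one dimension whose increments are i.i.d.\ and log-concave. The class contains nonlinear versions of Hammersley's harness process and all nearest-neighbor zero range processes with nondecreasing Lipschitz rates. Let $v$ be the macroscopic velocity as a function of the slope. At every slope where $v''\ne0$ we prove that the height variance along the characteristic has exact order $t^{2/3}$, that all moments of the two-point function live on the scale $t^{2/3}$, and that the height process is tight in the KPZ scaling, with non-Gaussian limit points. Where $v''=0$ the variance is $O(t^{1/2}\log t)$. The dynamics is not assumed to be convex, integrable, or close to a solvable model.
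\end{abstract}
\maketitle

\section{Introduction}

Hammersley's harness process \cite{Ha} is a random interface in which each height is repeatedly replaced by a weighted average of nearby heights and then perturbed by independent noise. Sepp\"al\"ainen and Zhai \cite{SZ} described its invariant distributions and proved that in one dimension it belongs to the Edwards-Wilkinson (EW) class, with Gaussian fluctuations of order $t^{1/4}$. They presented this as an instance of a general prediction, which goes back to \cite{vBKS,KPZ}. According to the prediction, the class of a growth process can be read off from its macroscopic velocity $v(\rho)$ at slope $\rho$. A linear $v$ should give EW behavior. A nonlinear $v$ should give the Kardar-Parisi-Zhang (KPZ) exponents, namely fluctuations of order $t^{1/3}$ and correlations over distances $t^{2/3}$.

This paper proves the prediction, at the level of exponents, for monotone processes with product invariant distributions. The basic example is the nonlinear harness
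\be\label{harness}
\begin{aligned}
dh_t(x)=\bigl\{&(1+\gamma)V'\bigl(h_t(x+1)-h_t(x)\bigr)\\
&-(1-\gamma)V'\bigl(h_t(x)-h_t(x-1)\bigr)\bigr\}\,dt+\sqrt2\,dB_t(x),\qquad x\in\Z,
\end{aligned}
\ee
with a convex potential $V$ and $|\gamma|\le1$. For quadratic $V$ this is a linear harness in continuous time. We shall see that for $\gamma\neq 0$ any other $V$ with bounded $V''$ produces the KPZ exponents at all but isolated slopes.

Outside exactly solvable models, sharp bounds for such processes have come from the coupling method of Cator and Groeneboom \cite{CG} and Bal\'azs and Sepp\"al\"ainen \cite{BS10}. Bal\'azs, Komj\'athy and Sepp\"al\"ainen \cite{BKS1} formulated it for a general family of deposition processes, conditionally on a property they called microscopic concavity. That property has been verified for simple exclusion, for totally asymmetric zero range processes whose rates are concave with exponentially decaying slope \cite{BKS1}, and for the exponential bricklayers process \cite{BKS2}. Landon, Noack and Sosoe \cite{LNS} obtained the exponents for totally asymmetric diffusions of the form \eqref{harness} under conditions that include a sign condition on $V'''$; see \cite{LS} for tail bounds. In all these cases the dynamics itself is convex or concave.

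Without such a sign, the main tool has been the resolvent method of \cite{LQSY}. For lattice gases with $v''\ne0$ it places the diffusivity between $t^{1/4}$ and $t^{1/2}$ in the sense of Laplace transforms \cite{QV13}, whereas the predicted order is $t^{1/3}$. The gap has been closed when the process can be compared with the totally asymmetric simple exclusion process \cite{QV07}. A different line of work treats general nonlinearities by sending the asymmetry or the noise to zero with the scaling parameter \cite{GJ,GJS,DGP,AC,LLWZ}. In the present paper the dynamics is fixed.

\smallskip

The contributions of the paper are the following.

(i) We prove two-sided bounds with the KPZ exponents under the single macroscopic condition $v''(\rho)\ne0$. For Lipschitz rates this removes the hypothesis of microscopic concavity from the variance and diffusivity bounds of \cite{BKS1}. To our knowledge it is the first result of this kind for velocities that are neither convex nor concave.

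(ii) We prove that the condition is necessary. For \eqref{harness} and for zero range processes the fluctuation exponent exists at every slope. It equals $1/3$ if $v''(\rho)\ne0$ and $1/4$ otherwise.

(iii) We bound all moments of the two-point function and of the height on the KPZ scale, and obtain process-level tightness.

\smallskip

The upper bound rests on one observation. Raising the initial heights can only raise a later height, and raising all of them by one unit raises it by one unit. The response of a later height to the initial profile is therefore a probability measure on $\Z$. The resolvent method estimates such responses in $L^2$. We estimate them in $L^1$, where they cost nothing, and log-concavity preserves their positivity under averaging over blocks. If $L(t)$ is the width of the two-point function, this leads to the differential inequality $LL'\le C\sqrt L$, whose solutions grow at most like $t^{2/3}$. No second class particles are compared.

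Several ingredients are borrowed. The variance identity \eqref{var-id} is known \cite{FF,PS,BS07}. The repeated doubling of blocks comes from the second order Boltzmann-Gibbs principle of Gon\c calves and Jara \cite{GJ}. The lower bound correlates the height with the square of the conserved quantity, in the spirit of Doyon's projection bounds \cite{Do}. The recursion for the moments of the height resembles that of Noack and Sosoe \cite{NS}.

\subsection*{Organization of the paper}
Section \ref{sec:model} introduces the processes and their invariant distributions, and Section \ref{sec:fluct} states the results. The proofs occupy the other sections: Section \ref{sec:two} treats the two-point function, Section \ref{sec:up} the upper bounds, Section \ref{sec:low} the lower bounds, and Section \ref{sec:tight} moments and tightness. A lemma on i.i.d.\ variables conditioned on their sum is proved in the appendix.

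\subsection*{Notation and conventions}
$\mP$, $\mE$, $\mVar$ and $\mCov$ refer to the stationary process, and $\|\cdot\|_m$ is the $L^m(\mP)$ norm. The letters $P$ and $E$ refer to the auxiliary integer-valued variables $X$ and $Q_t$. Shifts are $(\theta_x\eta)(y)=\eta(x+y)$, and $f_x=f\circ\theta_x$. Constants $0<c,C<\infty$ may change from line to line. They may depend on the model, the slope and the order of a moment, but not on $t$ or $x$ unless this is indicated.

\section{The process and its invariant distributions}\label{sec:model}

\subsection{The model}
The state is a height function $h$ on $\Z$ of at most polynomial growth, with increments $\eta(x)=h(x)-h(x-1)$ in a set $I$. We consider two types of dynamics.

\smallskip
(D) Heights are real, $I=\R$, and $dh_t(x)=J_x(\eta_t)\,dt+\sqrt2\,dB_t(x)$ with independent Brownian motions $B(x)$.

(J) Heights are integers and $I$ is an interval of $\Z$ with at least two points. The height at $x$ jumps by $\pm1$ at rate $c^\pm_x(\eta)$, and this rate is zero if the jump would take an increment out of $I$. We put $J=c^+-c^-$.
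\smallskip

In both cases $h_t(x)-\int_0^tJ_x(\eta_s)\,ds$ is a martingale, and we call $J$ the drift. We assume that for some integer $r\ge1$
\be\label{A1}
\text{$J$ in case (D), and $c^\pm$ in case (J), are Lipschitz functions of $(\eta(y))_{-r<y\le r}$.}
\ee
We also assume monotonicity: for height functions $h\le h'$ with $h(0)=h'(0)$,
\be\label{A2}
J(\eta)\le J(\eta')\ \text{ in case (D)},\qquad c^+(\eta)\le c^+(\eta'),\ \ c^-(\eta)\ge c^-(\eta')\ \text{ in case (J)}.
\ee

The process is constructed in the usual way. Each site has its own noise. This is a Brownian motion, or else two Poisson processes on $\R_+^2$ whose points $(t,u)$ trigger a jump when $u$ is below the current rate. One freezes the heights outside a finite interval and lets the interval grow. For two solutions with the same noise at $x$, \eqref{A1} gives
\be\label{gron}
\mE|h_t(x)-h'_t(x)|\le \mE|h_0(x)-h_0'(x)|+C\int_0^t\sum_{|y-x|\le r}\mE|h_s(y)-h'_s(y)|\,ds ,
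\ee
and iteration of \eqref{gron} shows that the approximations converge. By \eqref{A2}, for solutions with the same noise and any constant $\kappa$ (an integer in case (J)),
\be\label{order}
h_0\le h_0'+\kappa\quad\Longrightarrow\quad h_t\le h'_t+\kappa .
\ee

\subsection{Invariant distributions}
Let $\nu$ be a log-concave probability measure with support $I$. In case (D) this means a positive log-concave density, and in case (J) it means $\nu(k)^2\ge\nu(k-1)\nu(k+1)$. The tilted measures $\nu_\lambda(dy)\propto e^{\lambda y}\nu(dy)$ exist for $\lambda$ in an open interval and have exponential tails. Write $\rho$ for the mean and $\chi$ for the variance of $\nu_\lambda$. Then $d\rho/d\lambda=\chi>0$, so the slope $\rho$ can serve as the parameter. Our last assumption is this:
\be\label{A3}
\begin{aligned}
&\text{each $\nu_\lambda^{\otimes\Z}$ is invariant for $\eta_t$, and the time reversal of the stationary}\\
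&\text{process is a process of the same type that satisfies \eqref{A1} and \eqref{A2},}\\
&\text{with coefficients that do not depend on $\lambda$.}
\end{aligned}
\ee
The drift of the reversed process is denoted by $J^*$. Its monotonicity is needed only in Section \ref{sec:tight}.

From now on $h_0(0)=0$ and $\eta_0\sim\nu_\lambda^{\otimes\Z}$. The velocity and the characteristic speed are
\[
v(\rho)=\mE J=-\mE J^*,\qquad b=-v'(\rho).
\]
The function $v$ is real analytic. So either $v$ is affine, or $v''$ has only isolated zeros. We write
\[
x_t=\fl{bt},\qquad \bar\eta(x)=\eta(x)-\rho,\qquad \bar h_t(x)=h_t(x)-\mE h_t(x)=h_t(x)-\rho x-tv(\rho).
\]

In the next two examples \eqref{A3} is a standard computation on a finite ring, and it passes to $\Z$ by \eqref{gron}.

\begin{example}[Nonlinear harness]\label{ex1}
In \eqref{harness} let $V\in C^2$ with $0\le V''\le C$ and $\int e^{-V}<\infty$, and let $|\gamma|\le1$. Then $\nu\propto e^{-V}$,
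\[
J=(1+\gamma)V'(\eta(1))-(1-\gamma)V'(\eta(0)),
\]
and time reversal replaces $\gamma$ by $-\gamma$. The velocity $v=2\gamma\lambda$ is affine in $\rho$ only if $\gamma=0$ or $V$ is quadratic. If $\gamma\ne0$ and $V$ is even but not quadratic, then $v''$ takes both signs.
\end{example}

\begin{example}[Zero range process]\label{ex2}
Let $I=\{0,1,2,\dots\}$, let $g$ be nondecreasing and Lipschitz with $g(0)=0<g(1)$, and let $0\le\alpha\le1$. Put $c^+=\alpha g(\eta(1))$ and $c^-=(1-\alpha)g(\eta(0))$. The invariant marginals are proportional to $z^k/(g(1)\cdots g(k))$, and time reversal replaces $\alpha$ by $1-\alpha$. The velocity $v=(2\alpha-1)z$ is affine in $\rho$ only if $\alpha=1/2$ or $g$ is linear. The second case is that of independent particles.
\end{example}

The other deposition processes of \cite{BS07,BKS1}, such as bricklayers and misanthrope processes, also satisfy the assumptions when their rates are Lipschitz.

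The two-point function is $S_t(x)=\mCov(\eta_t(x),\eta_0(0))$.

\begin{proposition}\label{prop:S}
$S_t/\chi$ is a probability distribution on $\Z$. If $Q_t$ has this distribution, then $EQ_t=bt$ and
\be\label{var-id}
\mVar\,h_t(x)=\chi\,E|Q_t-x| .
\ee
\end{proposition}

For deposition processes, $Q_t$ is distributed as the position of a second class particle \cite{BS07}. For the linear harness it is, up to sign, the displacement of the backward random walk in the dual representation of \cite{FN,SZ}.

\section{Height fluctuations}\label{sec:fluct}

Assumptions \eqref{A1}, \eqref{A2} and \eqref{A3} are in force throughout, and the slope $\rho$ is fixed.

\begin{theorem}[KPZ exponents]\label{thm:kpz}
Suppose $v''(\rho)\ne0$ and let $m\ge1$. There are constants $C$ and $t_0$ such that for $t\ge t_0$ and $x\in\Z$
\begin{align}
C^{-1}t^{2m/3}&\le E|Q_t-bt|^m\le Ct^{2m/3},\label{Q-bd}\\
C^{-1}\bigl(t^{2/3}+|x-bt|\bigr)&\le\mVar\,h_t(x)\le C\bigl(t^{2/3}+|x-bt|\bigr).\label{h-bd}
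\end{align}
The upper bounds hold for all $t\ge1$ and do not require $v''(\rho)\ne0$.
\end{theorem}

In particular the diffusivity $t^{-1}E(Q_t-bt)^2$ has exact order $t^{1/3}$. The next theorem shows that the condition on $v''$ cannot be dropped.

\begin{theorem}[Slopes without curvature]\label{thm:flat}
Suppose $v''(\rho)=0$ and let $m\ge1$. Then for $t\ge2$
\[
E|Q_t-bt|^m\le C\bigl(t^{1/2}\log t\bigr)^m\qquad\text{and}\qquad \mVar\,h_t(x_t)\le Ct^{1/2}\log t .
\]
In Examples \ref{ex1} and \ref{ex2} we also have $\mVar\,h_t(x_t)\ge c\,t^{1/2}(\log t)^{-2}$ for large $t$.
\end{theorem}

\begin{corollary}
In Examples \ref{ex1} and \ref{ex2}, at every slope,
\[
\lim_{t\to\infty}\frac{\log\mVar\,h_t(x_t)}{2\log t}=\begin{cases}1/3,& v''(\rho)\ne0,\\ 1/4,& v''(\rho)=0.\end{cases}
\]
The first case occurs at all but isolated slopes, unless the dynamics is symmetric {\rm(}$\gamma=0$, $\alpha=1/2${\rm)} or linear {\rm(}$V$ quadratic, $g$ linear{\rm)}.
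\end{corollary}

The last result concerns the height process in the KPZ scaling,
\[
Z_n(t,u)=n^{-1/3}\,\bar h_{\fl{nt}}\bigl(x_{\fl{nt}}+\fl{un^{2/3}}\bigr),\qquad (t,u)\in\R_+\times\R .
\]

\begin{theorem}[Moments and tightness]\label{thm:tight}\

{\rm(a)} For $m\ge1$, $t\ge1$ and $x\in\Z$, $\ \|\bar h_t(x)\|_m\le C(t^{1/3}+|x-bt|^{1/2})$.

{\rm(b)} Every subsequence of $\{Z_n\}$ has a further subsequence that converges weakly, uniformly on compact sets, to a continuous process $Z$.

{\rm(c)} If $v''(\rho)\ne0$, then the variance of $Z(t,u)$ is bounded above and below by constant multiples of $t^{2/3}+|u|$, and $Z$ is not a Gaussian process.
\end{theorem}

\begin{remark}
The limit in (c) is expected to be the stationary KPZ fixed point, but we do not identify it. The powers of the logarithm in Theorem \ref{thm:flat} are not claimed to be sharp. Some logarithm should be present: when $v''(\rho)=0\ne v'''(\rho)$, the predicted variance has order $t^{1/2}(\log t)^{1/4}$ \cite{DS}.
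\end{remark}

\section{Proofs for the two-point function}\label{sec:two}

We first record a locality estimate. It is used only at fixed times.

\begin{lemma}\label{lm:local}
Let $t$ and $\lambda$ range over compact sets. Then $h_t(0)$ has bounded moments of all orders. Resampling the initial increments and the noise outside $[-R,R]$ changes $h_t(0)$ by $O(e^{-cR})$ in every $L^m$.
\end{lemma}

\begin{proof}
Write $h_t(0)$ as the integral of its drift plus a martingale. The moment bounds follow from stationarity, \eqref{A1} and the Burkholder-Davis-Gundy inequality. Let $h'$ be the resampled process. Then $\mE|h_s(y)-h'_s(y)|\le C(1+|y|)$ for all $y$, and \eqref{gron} holds for $|x|<R$ with a vanishing initial term. Iterating it about $R/r$ times gives the bound in $L^1$, and H\"older's inequality gives it in $L^m$.
\end{proof}

Consequently, at fixed times, covariances between polynomial or Lipschitz functions of variables $h_t(x)-h_0(x)$ and $\eta_t(x)$ at distant locations decay exponentially. This justifies the summations by parts below.

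Fix $t$ and $x$, and let $F(h)$ be the expectation of $h_t(x)$ when the initial profile is $h$. By \eqref{order},
\be\label{F-mon}
h\le h'+\kappa\quad\Longrightarrow\quad F(h)\le F(h')+\kappa .
\ee
In particular $F(h+\kappa)=F(h)+\kappa$, so for each site $a$ the difference $F-h(a)$ is a function of the increments. The next lemma defines the probability distribution that describes the response of $F$ to the initial profile.

\begin{lemma}\label{lm:X}
There is an integer-valued random variable $X$ such that for all $a,y\in\Z$
\be\label{X-def}
\mCov\bigl(F-h(a),\eta(y)\bigr)=\chi\bigl(P(X\ge y)-\ind\{y\le a\}\bigr).
\ee
Moreover $\chi P(X=y)=S_t(x-y)$.
\end{lemma}

\begin{proof}
The quantity $w(y)=\chi^{-1}\mCov(F-h(a),\eta(y))+\ind\{y\le a\}$ does not depend on $a$. It tends to $0$ as $y\to\infty$ and to $1$ as $y\to-\infty$. With $a=y-1$,
\[
\chi\bigl(w(y)-w(y+1)\bigr)=\mCov\bigl(F-h(y-1),\,\eta(y)-\eta(y+1)\bigr).
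\]
Normalize $h(y-1)=0$ and condition on all heights except $h(y)$. Both variables are then nondecreasing in $h(y)$, and the second has conditional mean zero by exchangeability. So the covariance is nonnegative, and \eqref{X-def} defines a distribution. Finally write
\[
\eta_t(x)=[h_t(x)-h_0(0)]-[h_t(x-1)-h_0(-1)]+\eta_0(0).
\]
Take the covariance with $\eta_0(y)$ and shift the second bracket by one site. This gives $S_t(x-y)=\chi(w(y)-w(y+1))$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:S}]
By Lemma \ref{lm:X}, $S_t/\chi$ is a probability distribution and $X$ is distributed as $x-Q_t$. Let $Y_n=h_t(x+n)-h_0(n)$, a stationary sequence in $n$. The variable
\[
h_t(x+n)-h_t(x)=Y_n-Y_0+h_0(n)
\]
has variance $\chi n$, and so does $h_0(n)$. Hence
\[
\mVar\,Y_0=\mCov(Y_0,Y_n)+\mCov(Y_0,h_0(n))-\mCov(Y_n,h_0(n)).
\]
As $n\to\infty$ the first term on the right vanishes. By \eqref{X-def} the second tends to $\chi\sum_{y\ge1}P(X\ge y)$, and $-\mCov(Y_n,h_0(n))$ tends to $\chi\sum_{y\le0}P(X<y)$. The sum of these limits is $\chi E|X|$, which is \eqref{var-id}. The identity $EQ_t=bt$ is the case $\Psi(u)=u$ of Lemma \ref{lm:evol} below.
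\end{proof}

We now derive the evolution equation of $S_t$. Split the reversed drift as
\be\label{Jhat}
J^*=-v(\rho)+\sum_{-r<y\le r}\beta_y\bar\eta(y)+\wh J,\qquad \beta_y=\chi^{-1}\mCov(J^*,\eta(y)).
\ee
Then $\wh J$ is Lipschitz, has mean zero, and is uncorrelated with every increment. Differentiating $\mE J^*=-v(\rho)$ in $\lambda$ gives $\sum_y\beta_y=b$. Therefore the expectation of $\wh J$ under the product measure with slope $\rho'$ is
\be\label{Jhat-mean}
-\bigl[v(\rho')-v(\rho)-v'(\rho)(\rho'-\rho)\bigr]=O(|\rho'-\rho|^k).
\ee
Here we may always take $k=2$, and we may take $k=3$ if $v''(\rho)=0$. Put
\[
K_t(x)=\mCov\bigl(h_t(x),\wh J(\eta_0)\bigr).
\]
Since $\wh J$ is uncorrelated with the initial heights, $K_t(x)$ decays exponentially as $|x|\to\infty$, and $\mCov(h_t(x),\wh J_y(\eta_0))=K_t(x-y)$.

\begin{lemma}\label{lm:evol}
For a polynomial $\Psi$ let $\Delta\Psi(u)=\Psi(u+1)-2\Psi(u)+\Psi(u-1)$ and
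\[
\mathcal D\Psi(u)=\sum_y\beta_y\bigl[\Psi(u+y)-\Psi(u+y-1)\bigr]-b\Psi'(u).
\]
Both operators lower the degree by at least two. The function $t\mapsto\sum_x\Psi(x-bt)S_t(x)$ is locally Lipschitz, and its derivative is
\[
\sum_x\mathcal D\Psi(x-bt)\,S_t(x)-\sum_x\Delta\Psi(x-bt)\,K_t(x).
\]
\end{lemma}

\begin{proof}
Run the process backward from time $t$. The martingale part of $\eta_0(0)-\eta_t(0)$ is uncorrelated with $\eta_t$. By stationarity,
\[
S_t(x)=S_0(x)+\int_0^t\mCov\bigl(\eta_s(x),(J^*_0-J^*_{-1})(\eta_0)\bigr)\,ds .
\]
By \eqref{Jhat} the integrand equals $\sum_y\beta_y[S_s(x-y)-S_s(x-y+1)]-\Delta K_s(x)$. Sum by parts against $\Psi(x-bt)$. The statement about the degree of $\mathcal D\Psi$ follows from $\sum_y\beta_y=b$.
\end{proof}

\section{Height fluctuations: upper bounds}\label{sec:up}

By Lemma \ref{lm:evol}, the task is to bound $K_t$. We do this in terms of $S_t$ itself, using only \eqref{F-mon} and the following theorem of Efron \cite{Ef} (see also \cite{SW}). If $Y_1,\dots,Y_n$ are independent and log-concave, all on $\Z$ or all with densities, then $\mE[f(Y_1,\dots,Y_n)\mid\sum Y_i=s]$ is nondecreasing in $s$ for every coordinatewise nondecreasing $f$. By Strassen's theorem this is equivalent to the following statement:
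\be\label{efron}
\begin{aligned}
&\text{the laws of $(Y_i)$ given $\textstyle\sum Y_i=s$ and given $\textstyle\sum Y_i=s'\ge s$}\\
&\text{can be coupled so that $Y_i\le Y_i'$ for all $i$.}
\end{aligned}
\ee

In the next two results $F$ and $X$ are as in Lemma \ref{lm:X}, and heights and increments are those at time $0$. The constants do not depend on the point $(t,x)$ that defines $F$, nor on the exponent $q$.

\begin{lemma}\label{lm:split}
Let $a<z<a'$ be sites, and normalize the heights to vanish at some site outside the open interval $(a,a')$. Let $\cA=\sigma\{h(y):y\notin(a,a')\}$, and let $h'(z)$ be a copy of $h(z)$ that is conditionally independent of it given $\cA$. Let $f$ be a square integrable function of $\cA$ and $h(z)$, and let $f'$ be its value at $h'(z)$. Suppose that $|f-f'|\le\Lambda|h(z)-h'(z)|$ for a random variable $\Lambda$. Then for $q\ge2$
\[
\bigl|\mCov\bigl(F,\,f-\mE[f\mid\cA]\bigr)\bigr|\le C\,(a'-a)\,\|\Lambda\|_{2q}\,P(a<X<a')^{1-1/q}.
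\]
\end{lemma}

\begin{proof}
Let $\wt F=\mE[F\mid\cA,h(z)]$, and let $\wt F'$ be its value at $h'(z)$. Raising $h(z)$ by $s>0$ increases the sum of the increments in $(a,z]$ by $s$, and decreases the sum in $(z,a']$ by $s$. Apply \eqref{efron} in each of these two blocks. In the resulting coupling every height rises by an amount between $0$ and $s$. By \eqref{F-mon}, $\wt F$ is nondecreasing and $1$-Lipschitz in $h(z)$. Thus
\[
\zeta=(\wt F-\wt F')\bigl(h(z)-h'(z)\bigr)\qquad\text{satisfies}\qquad 0\le\zeta\le\bigl(h(z)-h'(z)\bigr)^2 .
\]
Both $h(z)-h(a)$ and $h'(z)-h(a)$ are distributed as sums of $z-a$ independent increments. Hence $\|\zeta\|_2\le C(a'-a)$.

By exchangeability, $\mE[h(z)\mid\cA]$ is the linear interpolation between $h(a)$ and $h(a')$. Therefore
\[
h(z)-\mE[h(z)\mid\cA]=\sum_{a<y<a'}G(y)\bigl(\eta(y)-\eta(y+1)\bigr),
\]
where $G(y)=(y\wedge z-a)(a'-y\vee z)/(a'-a)$ is the Green function of the interval. From \eqref{X-def} and $0\le G\le a'-a$,
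\[
\mE\zeta=2\,\mCov\bigl(F,h(z)-\mE[h(z)\mid\cA]\bigr)=2\chi\sum_{a<y<a'}G(y)P(X=y)\le2\chi(a'-a)P(a<X<a').
\]
The covariance in the statement equals $\frac12\mE[(\wt F-\wt F')(f-f')]$, so its absolute value is at most $\mE[\zeta\Lambda]$. By H\"older's inequality,
\[
\mE[\zeta\Lambda]\le(\mE\zeta)^{1-1/q}\bigl(\mE[\zeta\Lambda^q]\bigr)^{1/q}\le(\mE\zeta)^{1-1/q}\,\|\zeta\|_2^{1/q}\,\|\Lambda\|_{2q}.\qedhere
\]
\end{proof}

Let $\mathcal L=\{2r,4r,8r,\dots\}$, and define
\[
\pi_\ell(y)=P\bigl(|X-y|<2\ell,\ |X|>|y|-r\bigr).
\]

\begin{proposition}\label{prop:key}
Let $k\in\{2,3\}$ be as in \eqref{Jhat-mean}. For all $y\in\Z$ and $q\ge2$,
\[
\bigl|\mCov(F,\wh J_y)\bigr|\le C\sum_{\ell\in\mathcal L}\Bigl(\frac q\ell\Bigr)^{(k-1)/2}\pi_\ell(y)^{1-1/q}.
\]
\end{proposition}

\begin{proof}
We average $\wh J_y$ over longer and longer blocks that extend away from the origin. Assume $y\ge0$. For $y<0$ the same argument is run to the left. Put $a=y-r$ and normalize $h(a)=0$. This does not change the covariance, because $\wh J_y$ is uncorrelated with the increments. Let $W_\ell=\bar\eta(a+1)+\dots+\bar\eta(a+\ell)$, and for $\ell\ge2r$ let $g_\ell(W_\ell)=\mE[\wh J_y\mid W_\ell]$.

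We first compare $\wh J_y$ with $g_{2r}(W_{2r})$. Let $\cA_i$ be generated by the heights outside $(a+i,a+2r)$, and let $f_i=\mE[\wh J_y\mid\cA_i]$. Then $f_0=g_{2r}(W_{2r})$ and $f_{2r-1}=\wh J_y$. Since $\wh J$ is Lipschitz, the coupling used in Lemma \ref{lm:split} shows that $f_{i+1}$ is Lipschitz in $h(a+i+1)$, with a deterministic constant. Apply the lemma to the sites $a+i<a+i+1<a+2r$ for $0\le i\le2r-2$. This gives
\[
\bigl|\mCov\bigl(F,\wh J_y-g_{2r}(W_{2r})\bigr)\bigr|\le C\pi_{2r}(y)^{1-1/q}.
\]

Next let $\ell\in\mathcal L$. Apply Lemma \ref{lm:split} to the sites $a<a+\ell<a+2\ell$ and to $f=g_\ell(W_\ell)$. In this case $\mE[f\mid\cA]=g_{2\ell}(W_{2\ell})$. By \eqref{Jhat-mean} and Lemma \ref{lm:ens} we can take
\[
\Lambda=\frac C\ell\,\min\Bigl\{1,\ \ell^{-1/2}+\frac{|W_\ell|+|W'_\ell|}{\ell}\Bigr\}^{k-1},
\]
where the resampled sum $W'_\ell$ has the same law as $W_\ell$. Bernstein's inequality gives $\mP(|W_\ell|\ge u\ell)\le2e^{-c\ell u^2}$ for $0\le u\le1$. Hence $\|\Lambda\|_{2q}\le C\ell^{-1}(q/\ell)^{(k-1)/2}$. Also $P(a<X<a+2\ell)\le\pi_\ell(y)$. We conclude that
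\[
\bigl|\mCov\bigl(F,g_\ell(W_\ell)-g_{2\ell}(W_{2\ell})\bigr)\bigr|\le C(q/\ell)^{(k-1)/2}\pi_\ell(y)^{1-1/q}.
\]
Finally, $g_\ell(W_\ell)$ is centered and $g_\ell$ is $C/\ell$-Lipschitz, so $g_\ell(W_\ell)\to0$ in $L^2$. Summing over $\ell$ completes the proof.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorems \ref{thm:kpz} and \ref{thm:flat}]
By \eqref{var-id} and Jensen's inequality it is enough to bound $E(Q_t-bt)^m$ for even $m\ge2$. Define $L=L(t)\ge1$ by
\[
L^m=1+E(Q_t-bt)^m .
\]
Take $F$ and $X$ for the point $(t,x_t)$. Then $X$ is distributed as $x_t-Q_t$, so $E|X|^m\le CL^m$. Also $K_t(x)=\mCov(F,\wh J_{x_t-x})$. Lemma \ref{lm:evol} with $\Psi(u)=u^m$ gives, for almost every $t$,
\be\label{ode1}
\frac d{dt}L^m\le CL^{m-2}+C\sum_y(L+|y|)^{m-2}\bigl|\mCov(F,\wh J_y)\bigr| .
\ee

For a given value of $X$, at most $C\min\{\ell,L+|X|\}$ sites $y$ satisfy the conditions in the definition of $\pi_\ell(y)$, and all of them have $|y|<|X|+r$. Therefore
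\[
\sum_y(L+|y|)^{m-1}\pi_\ell(y)\le C\,\frac{\ell\wedge L}{L}\,E(L+|X|)^m\le C(\ell\wedge L)L^{m-1}.
\]
Let $q\ge m+1$. Then $\sum_y(L+|y|)^{-(q-m+1)}\le4L^{-(q-m)}$, and H\"older's inequality yields
\begin{align*}
\sum_y(L+|y|)^{m-2}\pi_\ell(y)^{1-1/q}
&\le\bigl(C(\ell\wedge L)L^{m-1}\bigr)^{1-1/q}\bigl(4L^{-(q-m)}\bigr)^{1/q}\\
&\le CL^{m-2}\,(\ell\wedge L)\Bigl(\frac L{\ell\wedge L}\Bigr)^{1/q},
\end{align*}
with $C$ independent of $q$. Insert this and Proposition \ref{prop:key} in \eqref{ode1}, and divide by $L^{m-2}$:
\be\label{ode2}
LL'\le C+C\sum_{\ell\in\mathcal L}\Bigl(\frac q\ell\Bigr)^{(k-1)/2}(\ell\wedge L)\Bigl(\frac L{\ell\wedge L}\Bigr)^{1/q}.
\ee

Take $k=2$ and $q=m+1\ge3$. The terms in \eqref{ode2} increase geometrically up to $\ell\approx L$ and decrease geometrically after that. Thus $LL'\le CL^{1/2}$. Since $L(0)=1$, we get $L^{3/2}\le1+Ct$.

If $v''(\rho)=0$, take $k=3$ and $q=m+1+\log L$. The last factor in \eqref{ode2} is then at most $e$, and $LL'\le C(1+\log L)^2$. Hence $L\le Ct^{1/2}\log t$ for $t\ge2$.
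\end{proof}

\section{Height fluctuations: lower bounds}\label{sec:low}

Let $T_{2j}=\bar h_0(j)-\bar h_0(-j)$. The next proposition shows that the curvature of $v$ is carried by the initial increments within distance of order $t^{2/3}$.

\begin{proposition}\label{prop:third}
There is a constant $C$ such that for all $t\ge1$ and $j\ge1$
\[
\Bigl|\,\mE\bigl[\bar h_t(x_t)\,T_{2j}^2\bigr]-\chi^2v''(\rho)\,t\,\Bigr|\le C+Ct^{4/3}j^{-1/2}.
\]
\end{proposition}

\begin{proof}
Take $F$ and $X$ for the point $(t,x_t)$, with $h(0)=0$. The expectation in the statement equals $\mCov(F,T_{2j}^2)$.

We first identify its limit as $j\to\infty$. Let $F_j$ be obtained from $F$ by replacing the increments outside $(-j,j]$ by a fixed element of $I$. By \eqref{gron}, $F_j\to F$ in $L^2$ at an exponential rate, for fixed $t$ and locally uniformly in $\lambda$. The first two derivatives of $\mE F_j$ in $\lambda$ are $\mCov(F_j,T_{2j})$ and $\mCov(F_j,T_{2j}^2)$, and they converge locally uniformly. With $x_t$ held fixed, it follows that
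\be\label{second}
\lim_{j\to\infty}\mCov(F,T_{2j}^2)=\partial_\lambda^2\bigl(\rho x_t+tv(\rho)\bigr)=\chi^2v''(\rho)t+(\partial_\lambda\chi)(x_t-bt).
\ee
The last term is bounded.

List the sites in the order $1,0,2,-1,3,\dots$, call the $n$th one $y_n$, and let $T_n=\sum_{i\le n}\bar\eta(y_i)$. For even $n$ this agrees with the definition above. Let a prime indicate that $\eta(y_n)$ has been resampled. Given the other increments, $T_n^2-T_{n-1}^2$ has the constant mean $\chi$. Hence
\[
\mCov(F,T_n^2-T_{n-1}^2)=\tfrac12\,\mE\bigl[(F-F')\bigl(\eta(y_n)-\eta'(y_n)\bigr)(T_n+T_n')\bigr].
\]
Changing $\eta(y_n)$ shifts all heights on one side of the bond by the same amount. So by \eqref{F-mon} the product $(F-F')(\eta(y_n)-\eta'(y_n))$ has a fixed sign, and its absolute value $\zeta$ is at most $(\eta(y_n)-\eta'(y_n))^2$. By \eqref{X-def} and the upper bound in \eqref{Q-bd} with $m=4$,
\[
\mE\zeta=2\,|\mCov(F,\eta(y_n))|\le2\chi P(|X|\ge n/2)\le Ct^{8/3}n^{-4}.
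\]
The Schwarz inequality now gives
\[
|\mCov(F,T_n^2-T_{n-1}^2)|\le(\mE\zeta)^{1/2}\bigl(\mE[\zeta(T_n+T_n')^2]\bigr)^{1/2}\le Ct^{4/3}n^{-3/2}.
\]
Sum over $n>2j$ and use \eqref{second}.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem \ref{thm:kpz}]
Take $j=\fl{At^{2/3}}$, with $A$ a large constant. For large $t$, Proposition \ref{prop:third} gives
\be\label{third}
\bigl|\mE[\bar h_t(x_t)\,T_{2j}^2]\bigr|\ge\tfrac12\chi^2|v''(\rho)|\,t .
\ee
Since $\|T_{2j}^2\|_2\le Cj$, the Schwarz inequality yields $\mVar\,h_t(x_t)\ge ct^2/j^2\ge ct^{2/3}$. By \eqref{var-id}, $E|Q_t-bt|\ge ct^{2/3}$ for large $t$. Jensen's inequality then gives the lower bound in \eqref{Q-bd} for all $m\ge1$.

Because $EQ_t=bt$, we have $E|Q_t-x|\ge|x-bt|$. Consequently $E|Q_t-bt|\le2E|Q_t-x|$. These two inequalities and \eqref{var-id} give the lower bound in \eqref{h-bd}.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:flat}]
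In both examples $J+J^*=\psi(\eta(1))-\psi(\eta(0))$, with $\psi=2V'$ or $\psi=g$. Only $\beta_0$ and $\beta_1$ can be nonzero. The number $\sigma^2=\chi(\beta_1-\beta_0)$ equals $2$ in Example \ref{ex1} and $z$ in Example \ref{ex2}, so it is positive. Lemma \ref{lm:evol} with $\Psi(u)=u^2$ reads
\[
\frac d{dt}\,\chi E(Q_t-bt)^2=\sigma^2-2\sum_xK_t(x),\qquad K_t(x)=\int_0^t\mCov\bigl(J_x(\eta_s),\wh J(\eta_0)\bigr)\,ds .
\]
In the sum over $x$ we may replace $J_x$ by $-J^*_x$, because the difference telescopes. We may then replace $J^*_x$ by $\wh J_x$, because
\[
\sum_x\mCov\bigl(\eta_s(x),\wh J(\eta_0)\bigr)=\sum_x\bigl(K_s(x)-K_s(x-1)\bigr)=0 .
\]
Put $U_x=\int_0^t\wh J_x(\eta_s)\,ds$. Integration in time and stationarity give
\[
\chi E(Q_t-bt)^2=\sigma^2t+\sum_x\mCov(U_x,U_0)\ge\sigma^2t .
\]
By H\"older's inequality and the upper bound with $m=4$,
\[
E|Q_t-bt|\ge\frac{(E(Q_t-bt)^2)^{3/2}}{(E(Q_t-bt)^4)^{1/2}}\ge c\,t^{1/2}(\log t)^{-2}.
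\]
Now apply \eqref{var-id}.
\end{proof}

\section{Height fluctuations: moments and process-level tightness}\label{sec:tight}

\begin{proof}[Proof of Theorem \ref{thm:tight}]
(a) The increments at time $t$ are i.i.d., so it suffices to treat $x=x_t$ and even $m\ge4$. Let $Y_n=\bar h_t(x_t+n)-\bar h_0(n)$ and $Y=Y_0$. Then
\[
Y-Y_n=\sum_{y=1}^n\bigl[\eta_0(y)-\eta_t(x_t+y)\bigr],
\]
and $\mCov(Y^{m-1},Y_n)\to0$ by Lemma \ref{lm:local}. Therefore
\be\label{mom}
\mE Y^m=\sum_{y\ge1}\Bigl[\mCov\bigl(Y^{m-1},\eta_0(y)\bigr)-\mCov\bigl(Y^{m-1},\eta_t(x_t+y)\bigr)\Bigr].
\ee

Resample $\eta_0(y)$, keep the noise, and call the resulting height $Y'$. By \eqref{order}, the variable $\zeta=(Y-Y')(\eta_0(y)-\eta_0'(y))$ lies between $0$ and $(\eta_0(y)-\eta'_0(y))^2$. By \eqref{X-def}, $\mE\zeta=2\chi P(X\ge y)$. Interpolation gives
\[
\|\zeta\|_{m/2}\le\|\zeta\|_1^{1/m}\,\|\zeta\|_{m-1}^{1-1/m}\le CP(X\ge y)^{1/m}.
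\]
Hence
\[
\bigl|\mCov(Y^{m-1},\eta_0(y))\bigr|\le C\,\mE\bigl[\zeta\,(|Y|^{m-2}+|Y'|^{m-2})\bigr]\le C\,P(X\ge y)^{1/m}\,\|Y\|_m^{m-2}.
\]
The upper bound in \eqref{Q-bd}, for the moment of order $2m$, gives $P(X\ge y)^{1/m}\le C\min\{1,t^{4/3}y^{-2}\}$. The sum of these numbers over $y\ge1$ is at most $Ct^{2/3}$.

For the second covariance in \eqref{mom} consider the reversed process $h^*_s(x)=h_{t-s}(x_t+x)-h_t(x_t)$. It satisfies the same assumptions, its initial increments are $\eta_t(x_t+\cdot\,)$, and its characteristic speed is $-b$. Moreover $\bar h^*_t(-x_t)=-Y$. So the same estimate applies. Altogether $\|Y\|_m^m\le Ct^{2/3}\|Y\|_m^{m-2}$, which proves (a).

(b) Restrict $Z_n$ to the grid $n^{-1}\Z_+\times n^{-2/3}\Z$. By (a) and space-time stationarity, for grid points and every $m$,
\[
\|Z_n(t,u)-Z_n(s,u')\|_m\le C\bigl(|t-s|^{1/3}+|u-u'|^{1/2}\bigr).
\]
The same bound holds for the bilinear interpolation of the grid values. By the Kolmogorov-Chentsov criterion the interpolations are tight in the space of continuous functions. The distance between $Z_n$ and its interpolation is bounded by the modulus of continuity of the latter at the mesh size, which tends to zero in probability.

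(c) By (a), all joint moments converge along the subsequence. The variance bounds follow from \eqref{h-bd}. From \eqref{third} we get
\[
\mE\bigl[Z(1,0)\,\bigl(Z(0,A)-Z(0,-A)\bigr)^2\bigr]\ne0 .
\]
The process $Z$ is centered, and all third moments of a centered Gaussian process vanish. Hence $Z$ is not Gaussian.
\end{proof}

\appendix
\section{A lemma on conditioned sums}

The following is a version of the equivalence of ensembles with control of the derivative. Let $\eta(1),\eta(2),\dots$ be i.i.d.\ with law $\nu_\lambda$, and let $W_\ell=\sum_{i\le\ell}\bar\eta(i)$.

\begin{lemma}\label{lm:ens}
Let $f$ be a Lipschitz function of $\eta(1),\dots,\eta(n)$, and let $\Phi(\mu)$ be its expectation under $\nu_{\lambda+\mu}^{\otimes n}$. Suppose $\Phi(\mu)=O(|\mu|^k)$ as $\mu\to0$, for an integer $k\ge1$. For $\ell\ge n$ let $g_\ell(s)=\mE[f\mid W_\ell=s]$. Then for all possible values $s,s'$ of $W_\ell$,
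\[
|g_\ell(s)-g_\ell(s')|\le\frac C\ell\,\min\Bigl\{1,\ \ell^{-1/2}+\frac{|s|+|s'|}\ell\Bigr\}^{k-1}|s-s'| .
\]
\end{lemma}

\begin{proof}
In the coupling \eqref{efron} each coordinate increases by $|s-s'|/\ell$ on average, by exchangeability. So $g_\ell$ is $C/\ell$-Lipschitz. This proves the lemma when $\ell$ is bounded, and also when $|s|+|s'|\ge\e\ell$, for any fixed $\e>0$. In the remaining case we may assume $|s-s'|\le1$, by the triangle inequality.

Choose $\mu$ so that $W_\ell$ has mean $s$ under $\nu_{\lambda+\mu}^{\otimes\ell}$. Then $|\mu|\le C|s|/\ell$. Write $\mE_\mu$ for the expectation under this measure and $\wt\eta(i)$ for the variables centered under it. Let
\[
\varphi(u)=\mE_\mu e^{iu\wt\eta(1)},\qquad
\varphi_f(u)=\mE_\mu\bigl[(f-\Phi(\mu))\,e^{iu(\wt\eta(1)+\dots+\wt\eta(n))}\bigr].
\]
Conditioning on the sum removes the tilt. So by Fourier inversion $g_\ell(s+d)=\Phi(\mu)+N(d)/D(d)$, where
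\[
N(d)=\int\varphi_f(u)\,\varphi(u)^{\ell-n}e^{-iud}\,du,\qquad D(d)=\int\varphi(u)^\ell e^{-iud}\,du .
\]
The integrals are over $[-\pi,\pi]$ in the lattice case and over $\R$ otherwise. We regard $N$ and $D$ as functions of a real variable $d\in[-1,1]$.

The following estimates are uniform in small $\mu$. The function $\Phi$ is analytic in a complex neighborhood of $0$. For $|u|\le\e$ we have $|\varphi(u)|\le e^{-cu^2}$ and
\[
|\varphi_f(u)|=|\varphi(u)|^n\,|\Phi(\mu+iu)-\Phi(\mu)|\le C|u|\,(|\mu|+|u|)^{k-1}.
\]
For $|u|\ge\e$ we have $|\varphi(u)|\le\min\{1-c,C/|u|\}$. Indeed, in the lattice case the support is an interval of $\Z$, and otherwise the density has bounded variation. So this region contributes $O(e^{-c\ell})$ to $N$, $D$ and their derivatives. With $\Theta=(|\mu|+\ell^{-1/2})^{k-1}$ it follows that
\[
|N|\le C\ell^{-1}\Theta,\qquad|N'|\le C\ell^{-3/2}\Theta,\qquad|D'|\le C\ell^{-1}.
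\]
The substitution $u\mapsto u/\sqrt\ell$, as in the proof of the local central limit theorem, gives $|D|\ge c\,\ell^{-1/2}$ for large $\ell$. Hence $|(N/D)'|\le C\Theta/\ell$ on $[-1,1]$, and the lemma follows.
\end{proof}

\end{document}
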